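\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[H\"older continuous conductivities]{Uniqueness in Calder\'on's problem for H\"older continuous conductivities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a scalar conductivity on a Lipschitz domain in $\R^3$ is determined by its Dirichlet-to-Neumann map within the class of H\"older continuous functions of order $9/10$. The same method gives absolute continuity of the spectrum for periodic scalar conductivities which are H\"older continuous of order greater than $3/4$.
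\end{abstract}

\maketitle

\subsection*{Introduction and main results}

Calder\'on \cite{C} asked whether the conductivity of a body is determined by measurements of voltage and current on its surface, and much work has gone into finding out how much regularity this requires. In the plane, boundedness from above and below suffices \cite{AP}. In dimensions $d\geq 3$ uniqueness was proved for smooth conductivities in \cite{SU} and for conductivities with about $3/2$ derivatives in \cite{B1,BT,PPU}. It was then obtained for $C^1$ conductivities in \cite{HT}, for $W^{1,d}$ conductivities with $d=3,4$ in \cite{H} and, confirming a conjecture of Uhlmann \cite{U}, for Lipschitz conductivities in \cite{CR}; see also \cite{HKL,PV}. One full derivative has been regarded as a natural barrier, since unique continuation can fail for matrix coefficients which are H\"older continuous of every order less than one \cite{Pl}. As far as we know, it has been open in every dimension $d\geq 3$ whether there is an $s<1$ such that uniqueness holds in $C^s$.

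Here we answer this question in three dimensions. Let $\Omega\subset\R^3$ be a bounded Lipschitz domain and let $\gamma$ be a positive continuous function on $\overline\Omega$. For $f\in H^{1/2}(\partial\Omega)$ let $u\in H^1(\Omega)$ solve
\begin{equation}
\label{eq:cond}
\dv(\gamma\nabla u)=0 \quad\text{in}\ \Omega\,,\qquad u=f\quad\text{on}\ \partial\Omega\,.
\end{equation}
The Dirichlet-to-Neumann map $\Lambda_\gamma:H^{1/2}(\partial\Omega)\to H^{-1/2}(\partial\Omega)$ is defined by
$$
\langle\Lambda_\gamma f,\phi|_{\partial\Omega}\rangle=\int_\Omega\gamma\,\nabla u\cdot\nabla\phi\,dx\,,\qquad \phi\in H^1(\Omega)\,.
$$
We write $\gamma\in C^s$ if $|\gamma(x)-\gamma(x')|\leq C|x-x'|^s$ for all $x,x'$ in the domain of $\gamma$.

The main result of this paper is the following.

\begin{theorem}\label{main}
Let $\Omega\subset\R^3$ be a bounded Lipschitz domain and let $\gamma,\tilde\gamma\in C^{9/10}(\overline\Omega)$ be positive on $\overline\Omega$. If $\Lambda_\gamma=\Lambda_{\tilde\gamma}$, then $\gamma=\tilde\gamma$.
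\end{theorem}

No smallness is assumed, and the conductivities may be nowhere differentiable.

Our second result concerns periodic media. Its proof needs only a part of the argument, and so the range of exponents is larger.

\begin{theorem}\label{periodic}
Let $\gamma,\mu,V$ be real functions on $\R^3$, periodic with respect to a lattice $\Gamma$. Assume that $\gamma$ and $\mu$ are positive, that $\gamma\in C^s$ for some $s>3/4$ and that $\mu,\mu^{-1},V\in L^\infty$. Then the spectrum of $\mu^{-1}(-\dv\gamma\nabla+V)$ in $L^2(\R^3,\mu\,dx)$ is purely absolutely continuous.
\end{theorem}

When $\gamma$ has two derivatives, this problem reduces to the one for Schr\"odinger operators, which is treated in \cite{T,BS,Sh}. For matrix coefficients absolute continuity is known in the presence of a reflection symmetry \cite{Fri} and in generic cases \cite{gen}; see \cite{K} for a survey. The example in \cite{Fi} shows that Theorem \ref{periodic} fails for matrix coefficients for every $s<1$.

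Both theorems rest on an idea which we take from Frank's paper \cite{F} on complex surface potentials. There a singular perturbation of the Laplacian is controlled through its Birman--Schwinger operator, and a fractional power of the free resolvent is bounded in a trace ideal by interpolating between an operator norm bound for imaginary powers and a Hilbert--Schmidt bound for a higher power. (This builds on \cite{KRS,FSa}.) We apply this scheme to the Laplacian conjugated by $e^{y\cdot x}$, where $|y|$ is of the order of a large parameter $R$. For a $C^s$ conductivity the direct bound on the Birman--Schwinger operator is $R^{1-s}$, which diverges. Interpolation shows that for most $y$ the norm is essentially at most $R^{3/4-s}$. The weights that we use and the device of averaging over $y$ are due to Haberman and Tataru \cite{HT}, and operator norms were first averaged in \cite{H}.

This bound suffices for Theorem \ref{periodic}. In Theorem \ref{main} there is a second obstacle. The quadratic term in the Born series of the scattering amplitude can be of size $R^{2-2s}$, so it hides the linear term from which the conductivity is usually read off. We compute the average of the quadratic term exactly. The resulting formula, which is Proposition \ref{identity}, forces $\log(\gamma/\tilde\gamma)$ to have more than one derivative in $L^2$, even if $\gamma$ and $\tilde\gamma$ do not. After this gain we can let $R\to\infty$. The gain is related in spirit to the recovery of singularities from the Born approximation \cite{PS}.

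\begin{remark}
We do not claim that the exponents $9/10$ and $3/4$ are optimal. The restriction to three dimensions is essential for our proof. In dimension $d$ the power $R^{3-4s}$ in Corollary \ref{bs} becomes $R^{d-4s}$, which is of no use when $d\geq4$ and $s<1$.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection*{An averaged bound in trace ideals}

We write $\hat f(\xi)=\int e^{-i\xi\cdot x}f(x)\,dx$ and use the same letter for a function of $\xi$ and for the corresponding Fourier multiplier. The dot product and the pairing $\langle\cdot,\cdot\rangle$ are bilinear, while the inner product $(\cdot,\cdot)$ is antilinear in its first argument. The parameter $R$ is always large. The notation $A\lesssim B$ means $A\leq CB$ with a constant that may depend on the fixed data, such as $\Omega$ and the conductivities, but not on $R$ or on other frequency parameters. We write $A\sim B$ if $A\lesssim B\lesssim A$, and $A\lessapprox B$ if $A\leq C_\epsilon R^\epsilon B$ for every $\epsilon>0$.

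For $y$ in the shell $Y_R:=\{y\in\R^3:\ R\leq|y|\leq 3R\}$ the operator $e^{y\cdot x}(-\Delta)e^{-y\cdot x}$ has the symbol
$$
q(\xi):=(\xi+iy)\cdot(\xi+iy)=|\xi|^2-|y|^2+2i\,\xi\cdot y\,.
$$
It vanishes on the circle $\{\xi\perp y,\ |\xi|=|y|\}$, and $|q(\xi)|$ is the product of the smallest and the largest distance from $\xi$ to this circle. Denoting the smallest distance by $h(\xi)$, we have
\begin{equation}
\label{eq:q}
R\,h(\xi)\leq|q(\xi)|\sim(R+|\xi|)\,h(\xi)\,.
\end{equation}
We set
$$
T(\xi):=\one_{\{|\xi|\leq 6R\}}\,(1+|q(\xi)|)^{-1}\,.
$$
We also need a periodic version. Let $\T=\R^3/\Gamma$, let $\Gamma^*$ be the dual lattice and let $\mathcal B$ be a fundamental cell of $\Gamma^*$. For $\kappa\in\mathcal B$ we denote by $T_\kappa$ the operator in $L^2(\T)$ which multiplies the Fourier coefficient with index $n\in\Gamma^*$ by $T(n+\kappa)$, and similarly for other symbols.

\begin{proposition}\label{schatten}
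For $f\in L^2(\R^3)\cap L^\infty(\R^3)$,
$$
\int_{Y_R}\big\|T^{1/2}fT^{1/2}\big\|_{\mathfrak S^4}^4\,dy\lesssim(\log R)^3\,\|f\|_\infty^2\int_{\R^3}\frac{|\hat f(m)|^2}{|m|^2}\,dm\,.
$$
For $f\in L^\infty(\T)$ with mean zero,
$$
\int_{\mathcal B}\int_{Y_R}\big\|T_\kappa^{1/2}fT_\kappa^{1/2}\big\|_{\mathfrak S^4}^4\,dy\,d\kappa\lesssim(\log R)^3\,\|f\|_\infty^2\sum_{m\in\Gamma^*\setminus\{0\}}\frac{|\hat f(m)|^2}{|m|^2}\,.
$$
\end{proposition}

\begin{proof}
Consider the analytic family $T^zfT^z$, where $T^z=\one_{\{|\xi|\leq6R\}}(1+|q|)^{-z}$. For $\re z=0$ its operator norm is at most $\|f\|_\infty$, and for $\re z=1$ its Hilbert--Schmidt norm equals that of $TfT$. The three lines theorem in trace ideals \cite[Thm.~2.9]{Si} gives
$$
\big\|T^{1/2}fT^{1/2}\big\|_{\mathfrak S^4}^4\leq\|f\|_\infty^2\,\|TfT\|_{\mathfrak S^2}^2
=\frac{\|f\|_\infty^2}{(2\pi)^6}\iint|\hat f(m)|^2\,T(\xi)^2\,T(\xi+m)^2\,d\xi\,dm\,.
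$$
On the torus we obtain instead a sum over $m\in\Gamma^*$ and $\xi\in\kappa+\Gamma^*$, and integration in $\kappa$ turns the latter sum into an integral. In both cases it remains to show that
\begin{equation}
\label{eq:I}
\int_{Y_R}\int_{\R^3}T(\xi)^2\,T(\xi+m)^2\,d\xi\,dy\lesssim|m|^{-2}(\log R)^3\,.
\end{equation}

The left side vanishes unless $|m|\leq12R$, and after a rotation $m=(0,0,|m|)$. We regard it as an integral over $\zeta=\xi+iy\in\C^3$, $|\zeta|\leq9R$, and use the coordinates $\zeta_\pm=\zeta_1\pm i\zeta_2$ and $\zeta_3$. Then
$$
u:=q(\xi)=\zeta_+\zeta_-+\zeta_3^2\,,\qquad v:=q(\xi+m)=u+2|m|\zeta_3+|m|^2\,.
$$
For fixed $\zeta_+\neq0$ the map $(\zeta_-,\zeta_3)\mapsto(u,v)$ is a bijection of $\C^2$ with real Jacobian $4|m|^2|\zeta_+|^2$. Hence the region $|\zeta_+|\geq R^{-3}$ contributes at most a constant times
$$
\frac1{|m|^2}\int_{R^{-3}\leq|\zeta_+|\leq CR}\frac{d^2\zeta_+}{|\zeta_+|^2}\ \bigg(\int_{|u|\leq CR^2}\frac{d^2u}{(1+|u|)^2}\bigg)^2\lesssim\frac{(\log R)^3}{|m|^2}\,.
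$$
The remaining region has volume $\lesssim R^{-2}\lesssim|m|^{-2}$, and the integrand is at most one. This proves \eqref{eq:I}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection*{The Birman--Schwinger operator of a conductivity}

Let $3/4<s<1$ and $\gamma=e^{2g}$, where $g\in C^s(\R^3)$ is real and has compact support in a fixed open ball $B$. We will often use that $g\in H^{s'}$ for every $s'<s$.

The usual reduction to a Schr\"odinger operator is not available, so, similarly as in \cite{PPU}, we carry it out only for a mollification of $g$. Fix a real, even $\eta\in C_c^\infty(\{|x|<1\})$ with integral one and put
$$
\ell:=g*R^3\eta(R\,\cdot)\,,\qquad r:=g-\ell\,,\qquad b:=R^{-1}\nabla\ell\,.
$$
The functions $r$, $b$ and $R^{-2}\Delta\ell$ are uniformly $O(R^{-s})$. Let $Jv:=(Rv,\nabla v)$, which is a $\C^4$-valued function, and let $J^t$ be the formal transpose of $J$. We have
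$$
\gamma\,\nabla(e^{-\ell}v)\cdot\nabla(e^{-\ell}\phi)=e^{2r}(\nabla v-v\nabla\ell)\cdot(\nabla\phi-\phi\nabla\ell)\,.
$$
Expanding this and integrating the term $-\nabla\ell\cdot\nabla(v\phi)$ by parts, we find for $v\in H^1_{\rm loc}$
\begin{equation}
\label{eq:gauge}
-e^{-\ell}\dv\big(\gamma\nabla(e^{-\ell}v)\big)=-\Delta v+J^tFJv
\end{equation}
with the real symmetric $4\times4$ matrix
$$
F:=\begin{pmatrix}R^{-2}\Delta\ell+e^{2r}|b|^2&-(e^{2r}-1)\,b^t\\-(e^{2r}-1)\,b&(e^{2r}-1)I\end{pmatrix}.
$$
The parts of $F$ which are linear and quadratic in $g$ are
$$
F_1:=\begin{pmatrix}R^{-2}\Delta\ell&0\\0&2rI\end{pmatrix},\qquad
F_2:=\begin{pmatrix}|b|^2&-2r\,b^t\\-2r\,b&2r^2I\end{pmatrix},
$$
and we have
\begin{equation}
\label{eq:F}
\|F_1\|_\infty\lesssim R^{-s}\,,\qquad\|F-F_1\|_\infty\lesssim R^{-2s}\,,\qquad\|F-F_1-F_2\|_\infty\lesssim R^{-3s}\,.
\end{equation}
Moreover, $1-\hat\eta$ vanishes to second order at the origin. With $\nu(m):=|m|/(R+|m|)$ we therefore have
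\begin{equation}
\label{eq:Fhat}
|\hat F_1(m)|\lesssim\nu(m)^2\,|\hat g(m)|\,,\qquad\int\nu(m)^2\,|\hat g(m)|^2\,dm\lessapprox R^{-2s}\,.
\end{equation}

We define the Birman--Schwinger operator in $L^2(\R^3,\C^4)$ by
$$
K(y):=W^{1/2}FW^{1/2}\,,\qquad W(\xi):=\frac{R^2+|\xi|^2}{R+|q(\xi)|}\,.
$$
Note that $1\lesssim W\lesssim R$. Proposition \ref{schatten} has the following consequence.

\begin{corollary}\label{bs}
We have
$$
R^{-3}\int_{Y_R}\|K(y)\|^4\,dy\lessapprox R^{3-4s}\,.
$$
\end{corollary}

\begin{proof}
We have $W\lesssim R^2T$ for $|\xi|\leq6R$ and $W\lesssim1$ for $|\xi|>6R$. Splitting both factors $W^{1/2}$ next to $F_1$ accordingly and using \eqref{eq:F}, we obtain
\begin{equation}
\label{eq:split}
\|K(y)\|\lesssim R^{-2s}\|W\|_\infty+R^{-s}\|W\|_\infty^{1/2}+R^2\,\big\|T^{1/2}F_1T^{1/2}\big\|\,.
\end{equation}
The first two terms are $O(R^{1/2-s})$. By \eqref{eq:Fhat}, $\int|\hat F_1|^2|m|^{-2}\,dm\lessapprox R^{-2-2s}$. Thus Proposition \ref{schatten}, applied to the entries of $F_1$, bounds the average of the fourth power of the last term by $R^{8}\,R^{-3}\,R^{-2s}\,R^{-2-2s}=R^{3-4s}$, up to a factor $C_\epsilon R^\epsilon$.
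\end{proof}

Next, we relate $K(y)$ to Faddeev's operator \cite{Fa},
$$
G:=e^{-y\cdot x}\,q^{-1}\,e^{y\cdot x}\,.
$$
By \eqref{eq:q} the function $1/q$ is locally integrable. So $Gf$ is defined for compactly supported distributions $f$, and
\begin{equation}
\label{eq:G}
-\Delta Gf=f=G(-\Delta f)\,.
\end{equation}
If in addition $f\in H^{-1}$, then $Gf\in H^1_{\rm loc}$ by elliptic regularity. We fix a real $\chi\in C_c^\infty(\R^3)$ which equals one within distance $2$ of $B$, and so near the support of $F$, and we put
$$
S:=\chi\,e^{y\cdot x}JGJ^te^{-y\cdot x}\chi\,.
$$
The following is a variant of the localization lemma in \cite{HT}.

\begin{lemma}\label{local}
For $0\leq a\leq1$ we have $\|W^{-a}SW^{a-1}\|\lesssim1$. Moreover, there is a $c_0>0$, independent of $R$ and $y$, such that $\|K(y)\|\leq c_0$ implies that $1+SF$ is invertible in $L^2(\R^3,\C^4)$ and
$$
\|(1+SF)^{-1}S\|\lesssim R\,.
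$$
\end{lemma}

\begin{proof}
By \eqref{eq:q}, $W\sim(R+|\xi|)/(1+h)$, and therefore $W(\xi_1)\lesssim(1+|\xi_1-\xi_2|)^2\,W(\xi_2)$. The operator between the two factors $\chi$ in $S$ is a Fourier multiplier, whose symbol is bounded by a constant times $(R^2+|\xi|^2)/|q|\leq W(1+1/h)$. The integral of $1/h$ over any unit ball is bounded uniformly in $y$. Hence the kernel of $S$ in Fourier space is bounded by a constant times
$$
\int|\hat\chi(\xi_1-\xi)|\,W(\xi)\Big(1+\frac1{h(\xi)}\Big)|\hat\chi(\xi-\xi_2)|\,d\xi\lesssim\frac{W(\xi_1)^a\,W(\xi_2)^{1-a}}{(1+|\xi_1-\xi_2|)^4}\,,
$$
and Schur's test gives the first claim. With $S_0:=W^{-1/2}SW^{-1/2}$ we have
$$
1+SF=W^{1/2}\big(1+S_0K(y)\big)W^{-1/2}\,.
$$
This is invertible if $\|S_0K(y)\|\leq1/2$, and then
$$
(1+SF)^{-1}S=W^{1/2}\big(1+S_0K(y)\big)^{-1}S_0\,W^{1/2}
$$
has norm $O(R)$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

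\subsection*{The scattering amplitude to second order}

Let $\xi$ and $\xi'$ be zeroes of $q$ and put $k=\xi'-\xi$, $\zeta=\xi+iy$ and $\zeta'=\xi'+iy$. The functions $v_0=e^{i\zeta\cdot x}$ and $v_0'=e^{-i\zeta'\cdot x}$ are harmonic and their product is $e_k:=e^{-ik\cdot x}$. We set
$$
U_0:=\chi\,e^{y\cdot x}Jv_0=\chi\,(R,i\zeta)\,e^{i\xi\cdot x}\,,\qquad
U_0':=\chi\,e^{-y\cdot x}\,\overline{Jv_0'}=\chi\,(R,i\overline{\zeta'})\,e^{i\xi'\cdot x}\,.
$$
Both have $L^2$ norm $O(R)$. If $\|K(y)\|\leq c_0$, we define the scattering amplitude
$$
\A:=\big(U_0',\,F(1+SF)^{-1}U_0\big)\,.
$$

Let $\tilde\gamma=e^{2\tilde g}$ be a second conductivity of the same kind, and mark the objects associated with it by a tilde. We shall say that the two conductivities \emph{have the same data} if $\gamma=\tilde\gamma$ outside $\Omega$ and their restrictions to $\Omega$ satisfy $\Lambda_\gamma=\Lambda_{\tilde\gamma}$. For smooth conductivities the next lemma is contained in \cite{Na,No}.

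\begin{lemma}\label{same}
If $\gamma$ and $\tilde\gamma$ have the same data and $\|K(y)\|,\|\tilde K(y)\|\leq c_0$, then $\A=\tilde\A$.
\end{lemma}

\begin{proof}
Let $U=(1+SF)^{-1}U_0$ and $v=v_0-GJ^te^{-y\cdot x}FU\in H^1_{\rm loc}$. Then $\chi e^{y\cdot x}Jv=U$. Consequently $\Delta v=J^tFJv$ has compact support, and
$$
v=v_0-G\Delta v\,,\qquad\A=\int Jv_0'\cdot FJv\,dx=\langle\Delta v,v_0'\rangle\,.
$$
By \eqref{eq:gauge} the function $u=e^{-\ell}v$ solves $\dv(\gamma\nabla u)=0$ in $\R^3$. Let $\tilde u$ be equal to $u$ outside $\Omega$ and, inside $\Omega$, to the solution of \eqref{eq:cond} for $\tilde\gamma$ with the boundary values of $u$. Since the data are the same, $\dv(\tilde\gamma\nabla\tilde u)=0$ in $\R^3$. Thus $\tilde v=e^{\tilde\ell}\tilde u$ satisfies $\Delta\tilde v=J^t\tilde FJ\tilde v$.

The difference $\tilde v-v$ has compact support, so \eqref{eq:G} gives $\tilde v=v_0-G\Delta\tilde v$. It follows that $\tilde U=\chi e^{y\cdot x}J\tilde v$ solves $(1+S\tilde F)\tilde U=U_0$, and therefore $\tilde\A=\langle\Delta\tilde v,v_0'\rangle$. Finally, $\tilde\A-\A=\langle\tilde v-v,\Delta v_0'\rangle=0$.
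\end{proof}

The terms of first and second order in $g$ are
$$
\A_1:=(U_0',F_1U_0)\,,\qquad\A_2:=(U_0',F_2U_0)-(F_1U_0',SF_1U_0)\,.
$$
They make sense for all $y\in Y_R$. Since $2\zeta\cdot\zeta'=-|k|^2$, we have
\begin{equation}
\label{eq:A1}
\A_1=-|k|^2\,\hat g(k)\,,
\end{equation}
and Lemma \ref{local} with $a=1/2$ gives
\begin{equation}
\label{eq:A2bound}
|\A_2|\lesssim R^{2-2s}+\|W^{1/2}F_1U_0\|^2+\|W^{1/2}F_1U_0'\|^2\,.
\end{equation}

\begin{lemma}\label{born}
Let $Z:=R^{2-2s}+\|WF_1U_0\|+\|WF_1U_0'\|$. If $\|K(y)\|\leq c_0$, then
$$
|\A-\A_1-\A_2|\lesssim R^{1-2s}Z^2\,.
$$
\end{lemma}

\begin{proof}
Let $\Psi=SFU_0$ and $\Psi'=S^*FU_0'$. By Lemma \ref{local} with $a=0$ and $a=1$, by \eqref{eq:F} and by $W\lesssim R$, the norms of $\Psi$, $\Psi'$ and $S^*F_1U_0'$ are $O(Z)$. Expanding the inverse, we get
$$
\A=(U_0',FU_0)-(FU_0',\Psi)+(\Psi',F\Psi)-\big(F\Psi',(1+SF)^{-1}SF\Psi\big)\,.
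$$
The first term differs from $(U_0',(F_1+F_2)U_0)$ by $O(R^{2-3s})=O(R^{1-2s}Z)$. For the second term we have
$$
(FU_0',\Psi)-(F_1U_0',SF_1U_0)=((F-F_1)U_0',\Psi)+(S^*F_1U_0',(F-F_1)U_0)\,,
$$
which is $O(R^{1-2s}Z)$. The third term is $O(R^{-s}Z^2)$ and, by Lemma \ref{local}, the fourth is $O(R^{1-2s}Z^2)$. Since $Z\geq1$ and $s<1$, the lemma follows.
\end{proof}

For smooth $g$ the quadratic term can be written without reference to the splitting $g=\ell+r$. We abbreviate
$$
p=p(k,m):=-m\cdot(k-m)\,.
$$

\begin{lemma}\label{quad}
If $g\in C_c^\infty(B)$, then
$$
\A_2=(2\pi)^{-3}\int\Big(p-\frac{|m|^2\,|k-m|^2}{q(\xi+m)}\Big)\,\hat g(m)\,\hat g(k-m)\,dm\,.
$$
\end{lemma}

\begin{proof}
For harmonic $v$ we have $J^tF_1Jv=(\Delta\ell)v-2\nabla r\cdot\nabla v=(\Delta g)v-\Delta(rv)$. By \eqref{eq:G},
$$
(F_1U_0',SF_1U_0)=\big\langle(\Delta g)v_0',G((\Delta g)v_0)\big\rangle+2\int r(\Delta g)e_k+\int\nabla(rv_0')\cdot\nabla(rv_0)\,.
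$$
Using $2\nabla v_0\cdot\nabla v_0'=\Delta e_k$ and integrating by parts, we see that the last two terms add up to
$$
\int\big(|\nabla r|^2-2\nabla r\cdot\nabla g\big)e_k-2\int r\,\nabla g\cdot\nabla e_k\,,
$$
and that $(U_0',F_2U_0)=\int|\nabla\ell|^2e_k-2\int r\,\nabla g\cdot\nabla e_k$. Subtracting, we obtain
$$
\A_2=\int|\nabla g|^2e_k-\big\langle(\Delta g)v_0',G((\Delta g)v_0)\big\rangle\,.
$$
In Fourier space this is the stated formula.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection*{Averaging the amplitude}

Let $0<M\leq R^{1/5}$ and let $k$ belong to the shell $\Sigma_M:=\{M\leq|k|\leq2M\}$. Fix a non-negative $\beta\in C_c^\infty((1,2))$ with integral one. We choose a number $\rho$ with probability density $R^{-1}\beta(\rho/R)$ and, independently, a uniformly distributed unit vector $\omega\perp k$. Then we put
$$
\xi=\rho\,\omega-\frac k2\,,\qquad\xi'=\rho\,\omega+\frac k2\,,\qquad y=\tau\,\omega\times\frac k{|k|}\,,\qquad\tau=\sqrt{\rho^2+|k|^2/4}\,.
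$$
Thus $y\in Y_R$ and $q(\xi)=q(\xi')=0$. We write $\E_k$ for the expectation at fixed $k$, and $m_\perp$ for the component of a vector $m$ orthogonal to $k$. For fixed $m$,
\begin{equation}
\label{eq:ellipse}
q(\xi+m)=p+2|m_\perp|\,(\rho\cos\theta+i\tau\sin\theta)
\end{equation}
with a uniformly distributed angle $\theta$, independent of $\rho$. The same holds for $\xi'$ with $k$ replaced by $-k$.

We first bound the quantities which appear in \eqref{eq:A2bound} and in Lemma \ref{born}.

\begin{lemma}\label{moments}
Uniformly in $M$ and in $k\in\Sigma_M$,
\begin{align}
\label{eq:mom1}
\big(\E_k|\A_2|^2\big)^{1/2}&\lessapprox R^{2-2s}\,,\\
\label{eq:mom2}
\big\|\E_kZ^2\big\|_{L^2(\Sigma_M)}&\lessapprox M^{3/2}\big(R^{4-4s}+R^{3/2-s}\big)\,.
\end{align}
\end{lemma}

\begin{proof}
It suffices to treat the terms with $U_0$, since those with $U_0'$ are handled in the same way. Let $L:=R|m_\perp|+|m|^2+R$. We claim that
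\begin{equation}
\label{eq:EW}
\E_k\,W(\xi+m)^2\lesssim(\log R)\,(R+|m|)^4\,L^{-2}\,.
\end{equation}
Since $|k|^2\leq R$, we have $R+|p|\sim R+|m|^2$. If $12R|m_\perp|\leq R+|p|$, then \eqref{eq:ellipse} gives $R+|q(\xi+m)|\gtrsim L$, and \eqref{eq:EW} follows. Otherwise $R|m_\perp|\sim L$ and $|m|\lesssim R$. The map $(\rho,\theta)\mapsto(\rho\cos\theta,\tau\sin\theta)$ is injective, with Jacobian $\tau\cos^2\theta+\rho^2\tau^{-1}\sin^2\theta\sim R$. Hence $q(\xi+m)$ has a density $O(L^{-2})$ in the complex plane, supported in a disk $\{|u|\leq CR^2\}$. The integral of $(R+|u|)^{-2}$ over this disk is $O(\log R)$, so \eqref{eq:EW} holds in this case too.

By \eqref{eq:Fhat},
$$
\|W^aF_1U_0\|^2\lesssim R^2\int W(\xi+m)^{2a}\,\nu(m)^4\,|\hat g(m)|^2\,dm\,.
$$
For $a=1/2$ we apply Minkowski's inequality, \eqref{eq:EW} and $L\geq|m|^2$ to get
$$
\big(\E_k\|W^{1/2}F_1U_0\|^4\big)^{1/2}\lessapprox R^2\int\nu^2|\hat g|^2\,dm\lessapprox R^{2-2s}\,.
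$$
Together with \eqref{eq:A2bound} this proves \eqref{eq:mom1}.

For $a=1$ we get $\E_k\|WF_1U_0\|^2\lessapprox R^2\int|m|^4L^{-2}|\hat g|^2\,dm$. Integrating over the angle between $k$ and $m$, we see that
$$
\int_{\Sigma_M}L^{-4}\,dk\lesssim M^3\,(R|m|)^{-2}\,(|m|^2+R)^{-2}\,.
$$
Thus, for $1/2\leq s'<s$,
$$
\big\||m|^4L^{-2}\big\|_{L^2(\Sigma_M)}\lesssim\frac{M^{3/2}\,|m|^3}{R\,(|m|^2+R)}\leq M^{3/2}\,R^{-1/2-s'}\,|m|^{2s'}\,.
$$
Now \eqref{eq:mom2} follows from Minkowski's inequality and $g\in H^{s'}$.
\end{proof}

Next, we compute the mean of $\A_2$. The function $\Phi(u):=\int_0^{1/(2u)}\beta$ is smooth, equals one for $0\leq u\leq1/4$ and vanishes for $u\geq1/2$. Define
\begin{equation}
\label{eq:Q}
Q_R(f_1,f_2)(k):=(2\pi)^{-3}\int p\,\Big(1-\Phi\Big(\frac{R|m_\perp|}{|p|}\Big)\Big)\,\hat f_1(m)\,\hat f_2(k-m)\,dm\,.
\end{equation}
The symbol in \eqref{eq:Q} is invariant under $m\mapsto k-m$, so $Q_R$ is symmetric. The symbol vanishes unless $|p|\leq4R|m_\perp|$, and hence it vanishes for $|m|>5R$.

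\begin{lemma}\label{mean}
For $k\in\Sigma_M$ we have $|\E_k\A_2-Q_R(g,g)(k)|\lessapprox|k|^2R^{-2s}$.
\end{lemma}

\begin{proof}
Let $0<a_1<a_2$ and $p\in\R$ with $|p|\neq a_1$. We claim that
$$
\frac1{2\pi}\int_0^{2\pi}\frac{d\theta}{p+a_1\cos\theta+ia_2\sin\theta}=\frac{\sgn p}{\sqrt{p^2+a_2^2-a_1^2}}\ \one_{\{|p|>a_1\}}\,.
$$
Indeed, the left side is the sum of the residues in the unit disk of $1/P$, where $P(z)=\frac12(a_1+a_2)z^2+pz+\frac12(a_1-a_2)$. We have $P(0)<0$ and $P(\pm1)=a_1\pm p$. So for $|p|<a_1$ both roots lie in the disk and the residues cancel, while for $|p|>a_1$ only the root with the sign of $p$ lies there.

We use this with $a_1=2\rho|m_\perp|$ and $a_2=2\tau|m_\perp|$, in which case
\begin{equation}
\label{eq:lagrange}
p^2+a_2^2-a_1^2=p^2+|k|^2|m_\perp|^2=|m|^2\,|k-m|^2\,.
\end{equation}
The event $|p|>a_1$ has probability $\Phi=\Phi(R|m_\perp|/|p|)$. For $g\in C_c^\infty(B)$, Lemma \ref{quad}, \eqref{eq:ellipse} and Fubini's theorem therefore give
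\begin{equation}
\label{eq:meanexact}
\E_k\A_2-Q_R(g,g)(k)=-(2\pi)^{-3}\int(\sgn p)\big(|m||k-m|-|p|\big)\,\Phi\ \hat g(m)\,\hat g(k-m)\,dm\,.
\end{equation}
We have $|m_\perp|^2\leq|m||k-m|$ always, and $|m_\perp|\leq|p|/R$ where $\Phi\neq0$. By \eqref{eq:lagrange} and $|k|\leq R$,
\begin{align*}
\big(|m||k-m|-|p|\big)\,\Phi&=\frac{|k|^2\,|m_\perp|^2\,\Phi}{|m||k-m|+|p|}\\
&\leq|k|^2\min\Big\{1,\frac{|m||k-m|}{R^2}\Big\}\lesssim|k|^2\,\nu(m)\,\nu(k-m)\,.
\end{align*}
For fixed $R$ and $k$ all three terms in \eqref{eq:meanexact} are quadratic forms in $g$ which are continuous on $L^2(B)$. (For $\A_2$ this is seen from its definition and $\|S\|\lesssim R$.) Hence \eqref{eq:meanexact} remains true for $g\in C^s$, and the lemma follows from the Cauchy--Schwarz inequality and \eqref{eq:Fhat}.
\end{proof}

We can now state what the equality of the data says about the two conductivities.

\begin{proposition}\label{identity}
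Let $\gamma$ and $\tilde\gamma$ have the same data and put $w=g-\tilde g$ and $\sigma=g+\tilde g$. Then, for $0<M\leq R^{1/5}$,
$$
\big\||k|^2\hat w-Q_R(w,\sigma)\big\|_{L^2(\Sigma_M)}\lessapprox M^{3/2}\,R^{3/2-2s}\Big(R^{2-2s}+M^2\sup_{\Sigma_M}|\hat w|\Big)\,.
$$
\end{proposition}

\begin{proof}
Call $y$ exceptional if $\|K(y)\|>c_0$ or $\|\tilde K(y)\|>c_0$, and let $P(k)$ be the probability of this event at fixed $k$. If $k$ is chosen uniformly in $\Sigma_M$, then the law of $y$ is invariant under rotations and $|y|$ has a density $O(1/R)$. So $y$ has a density $O(R^{-3})$ on $Y_R$, and Corollary \ref{bs} and Chebyshev's inequality give
\begin{equation}
\label{eq:bad}
\int_{\Sigma_M}P(k)\,dk\lessapprox M^3\,R^{3-4s}\,.
\end{equation}

Let $X:=\A_1+\A_2-\tilde\A_1-\tilde\A_2$. By \eqref{eq:A1}, Lemma \ref{mean} and the symmetry of $Q_R$,
$$
\big||k|^2\hat w(k)-Q_R(w,\sigma)(k)\big|\lessapprox|\E_kX|+R^{1-2s}\,.
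$$
If $y$ is not exceptional, Lemmas \ref{same} and \ref{born} show that $|X|\lesssim R^{1-2s}(Z^2+\tilde Z^2)$. For exceptional $y$ we use $|X|\leq|k|^2|\hat w(k)|+|\A_2|+|\tilde\A_2|$, the Cauchy--Schwarz inequality and \eqref{eq:mom1}. This gives
$$
|\E_kX|\lessapprox R^{1-2s}\,\E_k\big(Z^2+\tilde Z^2\big)+P(k)^{1/2}\big(R^{2-2s}+|k|^2|\hat w(k)|\big)\,.
$$
We take the norm in $L^2(\Sigma_M)$ and insert \eqref{eq:mom2} and \eqref{eq:bad}. The claim follows because $R^{1-2s}$, $R^{5-6s}$ and $R^{5/2-3s}$ are all at most $R^{7/2-4s}$ when $3/4<s<1$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection*{A bilinear bound}

Estimating $Q_R(w,\sigma)$ pointwise would cost a factor $M^{3/2}$ in the norm of $L^2(\Sigma_M)$, which we cannot afford. The following lemma avoids this loss.

\begin{lemma}\label{bilinear}
Let $w,\sigma\in C^s(\R^3)$ have compact support and assume that $w\in H^t$ for some $t<2-s$. Then, for $1\leq M\leq R^{1/5}$,
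$$
\|Q_R(w,\sigma)\|_{L^2(\Sigma_M)}\lesssim M^{2-2s}+R^{2-s-t}\,.
$$
\end{lemma}

\begin{proof}
Let $\psi\in C_c^\infty(\{|m|<2\})$ be equal to one for $|m|\leq1$. We insert into \eqref{eq:Q} the partition of unity
$$
1=\psi\Big(\frac m{8M}\Big)+\sum_{N=16M,\,32M,\,\dots}\psi_N(m)\,,\qquad\psi_N(m):=\psi(m/N)-\psi(2m/N)\,.
$$
Only $N\leq10R$ contribute. In each of the remaining pieces we treat the symbols $p$ and $p\Phi$ separately.

\emph{The first piece.} On $\Sigma_M$ the symbol $p$ produces the Fourier transform of $\nabla w_0\cdot\nabla\sigma_0$, where $\hat w_0=\psi(\cdot/8M)\,\hat w$ and $\hat\sigma_0=\psi(\cdot/18M)\,\hat\sigma$. By H\"older continuity, $\|\nabla w_0\|_2\|\nabla\sigma_0\|_\infty\lesssim M^{2-2s}$. The symbol $\psi(m/8M)\,p\Phi$ is $O(M^2)$ and is supported where $|m|\lesssim M$ and $|m_\perp|\lesssim M^2/R$, which is a set of measure $O(M^5R^{-2})$. Since $\hat w$ and $\hat\sigma$ are bounded, its contribution has norm $\lesssim M^{17/2}R^{-2}\leq1$.

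\emph{The piece with index $N$.} Here $N/2\leq|m|\leq2N$ and $|k|\leq N/8$, so $p\sim N^2$ and $N/4\leq|k-m|\leq3N$. We may thus replace $\sigma$ by a smooth frequency localization $\sigma_N$ to an annulus of radius $\sim N$, for which
$$
\|\sigma_N\|_\infty+N^{-1}\|\nabla\sigma_N\|_\infty\lesssim N^{-s}\,.
$$
As before, the symbol $p$ produces the Fourier transform of a product of two gradients, and its norm is $O(N^{2-s-t})$.

To handle $p\Phi$, let $\alpha=N/(10R)\leq1$ and let $e$ run through a maximal $\alpha$-separated set of unit vectors. We split $\Sigma_M$ into disjoint measurable sets $\Sigma^e$ on which $|k/|k|-e|\leq\alpha$. For $k\in\Sigma^e$ the function $m\mapsto N^{-2}\psi_N\,p\,\Phi$ is supported in
$$
\Theta_e:=\{m:\ N/2\leq|m|\leq2N\,,\ |m\times e|\leq C\alpha N\}\,,
$$
and the sets $\Theta_e$ have bounded overlap. Let us rescale $m$ by $N$ in the direction $e$ and by $\alpha N$ in the orthogonal directions. In the new variables $RN^{-2}\,m\times k/|k|$ is linear with bounded coefficients, and $N^{-2}p$ is a polynomial with bounded coefficients which is bounded away from zero on the support of $\psi_N$. As $\Phi(|\cdot|)$ is smooth on $\R^3$, our function has bounded derivatives of all orders and is supported in a fixed cube, uniformly in $k\in\Sigma^e$. Expanding it in a Fourier series on a larger cube, we obtain
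$$
\psi_N\,p\,\Phi=N^2\,\one_{\Theta_e}(m)\sum_{j\in\Z^3}c_j(k)\,e^{ix_j\cdot m}\,,\qquad|c_j(k)|\lesssim(1+|j|)^{-4}\,,
$$
with points $x_j\in\R^3$ which do not depend on $k\in\Sigma^e$.

Define $w_e$ by $\hat w_e=\one_{\Theta_e}\hat w$. The $j$-th term produces $N^2c_j(k)$ times the Fourier transform of $w_e(\cdot+x_j)\,\sigma_N$. By Plancherel's theorem the sum over $j$ has norm $O(N^{2-s}\|w_e\|_2)$ in $L^2(\Sigma^e)$. Since $\sum_e\|w_e\|_2^2\lesssim N^{-2t}$, the norm in $L^2(\Sigma_M)$ is $O(N^{2-s-t})$. Summing over $N\leq10R$ completes the proof.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection*{Proof of Theorem \ref{main}}

In this section $s=9/10$.

\emph{Step 1. Extension.} It is known that $\gamma=\tilde\gamma$ on $\partial\Omega$; see \cite{Al,B2}. For continuous conductivities the argument is short, and we recall it. Let $x_0\in\partial\Omega$ and let $u_n$ be real solutions of \eqref{eq:cond} with $\int_\Omega\gamma|\nabla u_n|^2=1$, whose boundary values $f_n$ are supported within distance $1/n$ of $x_0$. They are bounded in $H^1(\Omega)$ by Poincar\'e's inequality. Every weak limit point is a solution with zero trace, so $u_n\to0$ in $L^2(\Omega)$. By Caccioppoli's inequality, $\nabla u_n\to0$ in $L^2$ outside any neighborhood of $x_0$. Dirichlet's principle now gives
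$$
1=\langle\Lambda_{\tilde\gamma}f_n,f_n\rangle\leq\int_\Omega\tilde\gamma\,|\nabla u_n|^2\,dx\to\frac{\tilde\gamma(x_0)}{\gamma(x_0)}\,,
$$
and by symmetry $\gamma(x_0)=\tilde\gamma(x_0)$.

We extend $g=\frac12\log\gamma$ to a function in $C^s(\R^3)$ with compact support in a ball $B\supset\overline\Omega$, and we extend $\tilde g=\frac12\log\tilde\gamma$ by setting it equal to $g$ outside $\Omega$. Since the boundary values agree, $\tilde g\in C^s(\R^3)$. The extended conductivities have the same data. We have to show that $w=g-\tilde g$ vanishes. As before, let $\sigma=g+\tilde g$.

\emph{Step 2. Gain of regularity.} Let $t_*:=\sup\{t:\ w\in H^t\}$, so that $t_*\geq9/10$. We claim that $t_*>11/10$. Suppose instead that $t_*=9/10+\delta$ with $0\leq\delta\leq1/5$, and let $0<t<t_*$. Since $w=\chi w\in H^t$, we have $|\hat w(k)|\lesssim(1+|k|)^{-t}$. Proposition \ref{identity} and Lemma \ref{bilinear} give, for $1\leq M\leq R^{1/5}$,
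$$
M^2\,\|\hat w\|_{L^2(\Sigma_M)}\lessapprox M^{1/5}+R^{11/10-t}+M^{3/2}R^{-1/10}+M^{7/2-t}R^{-3/10}\,.
$$
For large $M$ we choose $R=M^\vartheta$ with $\vartheta=26/5+5\delta$. Then $\|\hat w\|_{L^2(\Sigma_M)}\lessapprox M^{-t'}$, where
$$
t'=\min\Big\{\frac95\,,\ \ 2-\vartheta\Big(\frac{11}{10}-t\Big)\,,\ \ \frac12+\frac\vartheta{10}\,,\ \ t+\frac{3\vartheta}{10}-\frac32\Big\}\,.
$$
At $t=t_*$ these four numbers exceed $t_*$ by
$$
\frac9{10}-\delta\,,\qquad\frac3{50}+\frac{16\,\delta}5+5\delta^2\,,\qquad\frac3{25}-\frac\delta2\,,\qquad\frac3{50}+\frac{3\delta}2\,,
$$
respectively, and each of these is at least $1/50$. So $t'>t_*$ when $t$ is close to $t_*$. Summing over dyadic $M$, we find that $w\in H^{t''}$ for every $t''<t'$, which contradicts the definition of $t_*$.

\emph{Step 3. The limit $R\to\infty$.} By Step 2 there is an $a\in(1/10,1/2)$ with $w\in H^{1+a}$. Since $1-a<s$, we have $\sigma\in H^{1-a}$. Therefore $\int|p\,\hat w(m)\,\hat\sigma(k-m)|\,dm$ is finite and grows at most polynomially in $k$. For $k\neq0$ and almost every $m$ we have $\Phi(R|m_\perp|/|p|)\to0$ as $R\to\infty$. We fix an arbitrary $M>0$ and let $R\to\infty$ in Proposition \ref{identity}. The right side tends to zero, and by dominated convergence
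$$
|k|^2\,\hat w(k)=(2\pi)^{-3}\int p\,\hat w(m)\,\hat\sigma(k-m)\,dm\qquad\text{for almost every}\ k\,.
$$
Equivalently,
\begin{equation}
\label{eq:weak}
\langle\nabla\phi,\nabla w\rangle=\langle\nabla\sigma,\phi\nabla w\rangle\qquad\text{for all}\ \phi\in C_c^\infty(\R^3)\,,
\end{equation}
where the pairing is that of $H^{-a}$ and $H^a$.

Fix $s'\in(1-a,s)$. Functions in $C^{s'}$ with support in a fixed ball embed continuously into $H^{1-a}$ and, since $s'>a$, act as bounded multipliers on $H^a$. The mollifications of a compactly supported $C^s$ function converge in $C^{s'}$. Thus \eqref{eq:weak} extends to all compactly supported $\phi\in C^s$. Let $\sigma_n$ be mollifications of $\sigma$ and take $\phi=we^{\sigma_n}$, which also belongs to $H^1$. We obtain
$$
\int e^{\sigma_n}|\nabla w|^2\,dx=\big\langle\nabla(\sigma-\sigma_n),\,we^{\sigma_n}\nabla w\big\rangle\,.
$$
Here $\nabla(\sigma-\sigma_n)\to0$ in $H^{-a}$, while $we^{\sigma_n}\nabla w$ is bounded in $H^a$. Hence $\int e^\sigma|\nabla w|^2\,dx=0$. Since $w$ has compact support, $w=0$. \qed

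%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection*{Proof of Theorem \ref{periodic}}

We use the criterion of Thomas \cite{T} in the following standard form; see \cite{BS,FSo,K}. The operator in the theorem has no singular continuous spectrum and, if $\lambda$ is an eigenvalue, then for every $\zeta\in\C^3$ there is a non-zero $u\in H^1(\T)$ with
\begin{equation}
\label{eq:bloch}
(-i\nabla+\zeta)\cdot\gamma\,(-i\nabla+\zeta)u+(V-\lambda\mu)u=0\,.
\end{equation}
So, given $\lambda\in\R$, it suffices to find one $\zeta=\kappa+iy$ for which \eqref{eq:bloch} has only the trivial solution.

We may assume that $s<1$. We define $\ell$, $F$ and $F_1$ from the periodic function $g=\frac12\log\gamma$ as before. Then \eqref{eq:gauge}, \eqref{eq:F} and \eqref{eq:Fhat} remain valid, with a sum over $\Gamma^*$ in place of the integral, and $F_1$ has mean zero. Let $F'$ be obtained from $F$ by adding $R^{-2}e^{-2\ell}(V-\lambda\mu)$ to the upper left entry. We still have $\|F'-F_1\|_\infty\lesssim R^{-2s}$.

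By \eqref{eq:q}, the set $\{\xi:\ |q(\xi)|\leq cR^{1/2}\}$ has measure $O(c^2)$. Thus we can fix a small $c>0$ such that, for each $y\in Y_R$, at least half of all $\kappa\in\mathcal B$ satisfy
\begin{equation}
\label{eq:gap}
|q(n+\kappa)|>cR^{1/2}\qquad\text{for all}\ n\in\Gamma^*\,.
\end{equation}
For such $\kappa$ consider the symbol $W'(\xi):=(R^2+|\xi|^2)/|q(\xi)|$ on $\kappa+\Gamma^*$. It is $O(R^{3/2})$ everywhere, $O(R^2T)$ for $|\xi|\leq6R$ and $O(1)$ for $|\xi|>6R$. As in \eqref{eq:split}, the operator $K':=(W'_\kappa)^{1/2}F'(W'_\kappa)^{1/2}$ satisfies
$$
\|K'\|\lesssim R^{3/2-2s}+R^{3/4-s}+R^2\,\big\|T_\kappa^{1/2}F_1T_\kappa^{1/2}\big\|\,.
$$
By the second part of Proposition \ref{schatten}, the fourth power of the last term has average $\lessapprox R^{3-4s}$ over $\mathcal B\times Y_R$. Hence there is a pair $(\kappa,y)$ satisfying \eqref{eq:gap} for which $\|K'\|\lessapprox R^{3/4-s}$.

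Let $u$ solve \eqref{eq:bloch} with $\zeta=\kappa+iy$. By \eqref{eq:gauge}, the function $v=e^\ell u$ satisfies
$$
q_\kappa v=-e^{-i\zeta\cdot x}J^tF'Je^{i\zeta\cdot x}v\,.
$$
After conjugation by $e^{i\zeta\cdot x}$, both $J$ and $J^t$ are Fourier multipliers on $\T$ with symbols $O(R+|n+\kappa|)$. Applying $|q_\kappa|^{-1/2}$ to the equation, we get
$$
\big\||q_\kappa|^{1/2}v\big\|\lesssim\|K'\|\,\big\||q_\kappa|^{1/2}v\big\|\,,
$$
and the norm on the left is finite because $v\in H^1(\T)$. Since $s>3/4$, this forces $v=0$ when $R$ is large. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
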